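\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Unif}{Unif}
\DeclareMathOperator{\err}{err}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}

\begin{document}
\title{Local juntas in the $\ell^1$-grid and small sets with small edge-boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if $A\subset[k]^n$, $s=k|\partial A|/|A|$ and $0<t\le s$, then the uniform measure on $A$ is a mixture of measures which are, on average, within relative entropy $t$ of the uniform measure on a box restricting $t\exp(O(s/t))$ coordinates. Only the constant in the exponent can be improved. This contains the junta theorem of Benjamini, Ellis, Friedgut, Keller and Sen, and extends it to sets of arbitrarily small measure. We deduce a strong form of their conjecture on small sets with nearly minimal edge-boundary. We also prove a $p$-biased version, which settles the density-increment conjecture of Kahn and Kalai for every $p$.
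\end{abstract}

\section{Introduction}

Let $[k]=\{1,\ldots,k\}$. Two points of $[k]^n$ are adjacent in the {\em $\ell^1$-grid} if their $\ell^1$-distance is 1. The {\em edge-boundary} $\partial A$ of a set $A\subset[k]^n$ consists of the edges with exactly one end in $A$. For nonempty $A$ we write
$$\alpha=\frac{|A|}{k^n},\qquad s=\frac{|\partial A|}{\alpha k^{n-1}},$$
and call $\alpha$ the {\em measure} of $A$. Throughout, $C$ and $c$ denote positive absolute constants, which may change from line to line. In this notation the edge-isoperimetric inequality of \cite{bl} reads as follows.

\begin{theorem}[Bollob\'as, Leader]\label{thm:bl}
If $0<\alpha\le1/2$, then $s\ge\min_{d\in[n]}d\,\alpha^{-1/d}\ge e\ln(1/\alpha)$.
\end{theorem}

An {\em $M$-junta} is a Boolean function that depends on at most $M$ coordinates. Friedgut's junta theorem \cite{friedgut} was extended from the discrete cube to the grid in \cite{befks}.

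\begin{theorem}[Benjamini, Ellis, Friedgut, Keller, Sen]\label{thm:befks}
For every $A\subset[k]^n$ and $\epsilon>0$, the function $1_A$ differs on at most $\epsilon k^n$ points from an $M$-junta with $M\le\exp(C|\partial A|/(k^{n-1}\epsilon))$.
\end{theorem}

This is sharp for large sets. However, as its authors point out, it gives no information when $\alpha\le1/n$, and they ask for a description of small sets with nearly minimal boundary. We give such a description, in a form that includes Theorem \ref{thm:befks}.

\subsection{A local junta theorem for the $\ell^1$-grid}

A {\em box} is a product of $n$ intervals. Given a partition $\cP$ of $[k]$ into intervals, a set $J\subset[n]$ and a point $x$, let $B_J(x)$ be the box of those $y$ for which $y_j$ and $x_j$ lie in the same member of $\cP$ for every $j\in J$. We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy, with natural logarithms. The idea is to let the set $J$ of relevant coordinates depend upon the point.

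\begin{theorem}\label{thm:main}
Let $\emptyset\ne A\subset[k]^n$, let $X$ be uniform on $A$, and let $0<t\le s$. There are a partition $\cP$ of $[k]$ into at most $Cs/t$ intervals and a random set $J\subset[n]$, jointly distributed with $X$, such that, with $B=B_J(X)$,
\begin{enumerate}
\item[(i)] $\E|J|\le t\exp(Cs/t)$;
\item[(ii)] $I(X;J)\le4s$;
\item[(iii)] $\E\KL\big(\Law(X\mid J,B)\,\|\,\Unif(B)\big)\le t$.
\end{enumerate}
In particular, $\E\ln(|B|/|A\cap B|)\le t$.
\end{theorem}

The last assertion holds because $\Law(X\mid J,B)$ is supported on $A\cap B$. Example \ref{ex} shows that (i) is sharp up to the constant. For $t<1$, part (ii) lets us pool the likely values of $J$, and this recovers Theorem \ref{thm:befks}. The new range is that of large $t$: when $t$ is proportional to $s$, the bound in (i) is linear in $s$, whereas a junta may need exponentially many coordinates.

\subsection{Small sets with small edge-boundary}

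It is conjectured in \cite[Section 5]{befks} that if Theorem \ref{thm:bl} is tight for $A$ up to a factor $L$, then $A$ has density at least $(1+\delta)\alpha$ in some product set of measure at least $\alpha^{L'}$, where $\delta>0$ and $L'$ depend only on $L$. We prove considerably more.

\begin{corollary}\label{cor:small}
Let $L\ge1$ and $\delta,\epsilon\in(0,1)$. Suppose that $0<\alpha\le1/2$ and $s\le L\min_{d\in[n]}d\,\alpha^{-1/d}$. Then all but at most $\epsilon|A|$ points of $A$ lie in a box $B$ with
$$\frac{|A\cap B|}{|B|}\ge\alpha^{\delta}\qquad\text{and}\qquad\frac{|B|}{k^n}\ge\alpha^{\exp(CL/(\delta\epsilon))}.$$
\end{corollary}

Since $\alpha^{1/2}\ge\sqrt2\,\alpha$, the conjecture follows. The exponential dependence on $L/\delta$ is necessary, even for a single product set. The case $k=2$ proves the corresponding conjectures for the discrete cube, due to Ellis \cite{ellis} for arbitrary sets and to Kahn and Kalai \cite{kk} for increasing sets. (For an increasing set, changing all the fixed coordinates of a subcube to 1 cannot lower the density.)

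\subsection{Related work}

Bouyrie \cite{bouyrie} gave a common treatment of junta theorems in discrete and continuous spaces. For small subsets of the cube, Keller and Lifshitz \cite{kl} and Keevash and Long \cite{keevash-long} obtained approximations by unions of subcubes. Their bounds depend on the {\em additive} excess in the isoperimetric inequality. Keller and Lifshitz also showed that under a multiplicative hypothesis, approximation by subcubes of codimension $O(\log(1/\alpha))$ is impossible. This is why Corollary \ref{cor:small} has density $\alpha^\delta$ rather than $1-\delta$.

The closest result is due to Keevash, Lifshitz, Long and Minzer \cite{kllm}. In the cube, with a normalisation of $s$ that also covers biased measures, they find a subcube of codimension $O(s)$ with density at least $e^{-O(s)}$. This gives a density increment only if $s\le c\ln(1/\alpha)$, which Theorem \ref{thm:bl} rules out for the uniform measure. For large sets and biased measures, Liu and Meng \cite{lm}, building on Hatami \cite{hatami}, recently proved Friedgut's conjecture on approximation by narrow DNFs. Filmus and Minzer \cite{fm} then obtained the optimal width.

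We borrow the use of binary digits from \cite{befks}. Falik and Samorodnitsky \cite{fs} used martingale differences and entropy to study influences, and decompositions into mixtures of simpler measures appear in work of Eldan \cite{eldan} and Austin \cite{austin}. Our main new ingredient is a variational choice of the mixture, which we test against a random observation of the coordinates that carry its entropy.

\subsection{A biased version}

Let $\mu_p$ be the law of a random set $x\subset[n]$ containing each element independently with probability $p$. For an increasing family $A$, let
$$\Inf_p(A)=\sum_{j=1}^n\mu_p\{x:\ x\cup\{j\}\in A,\ x\setminus\{j\}\notin A\}.$$

\begin{theorem}\label{thm:biased}
Let $0<p<1$, let $A\neq\emptyset$ be increasing, and put $s=p\Inf_p(A)/\mu_p(A)$. For every $0<t\le s$ there is $S\subset[n]$ with
$$|S|\le t\exp(Cs/t)\qquad\text{and}\qquad\mu_p(A\mid x\supset S)\ge e^{-t}.$$
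\end{theorem}

Taking $t=\min\{s,\delta\ln(1/\alpha)\}$ gives the following.

\begin{corollary}\label{cor:kk}
Let $A$ be increasing with $0<\alpha=\mu_p(A)\le1/2$, and suppose that $p\Inf_p(A)\le L\alpha\ln(1/\alpha)$, where $L\ge1$. For every $\delta\in(0,1)$ there is $S$ with $|S|\le e^{CL/\delta}\ln(1/\alpha)$ and $\mu_p(A\mid x\supset S)\ge\alpha^\delta$.
\end{corollary}

Conjecture 4.1(a) of Kahn and Kalai \cite{kk} (Conjecture 6(a) in the arXiv version) asks for a constant-factor increment under this hypothesis, so it holds for every $p$. The result of \cite{kllm} covers the case where $L$ is a sufficiently small constant.

\subsection{Organization of the paper}

Section \ref{sec:main} contains the proof of Theorem \ref{thm:main} and the example showing its sharpness. Theorem \ref{thm:befks} and Corollary \ref{cor:small} are deduced in Section \ref{sec:cor}, and Theorem \ref{thm:biased} is proved in Section \ref{sec:biased}. Section \ref{sec:open} lists what remains open.

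\section{The local junta theorem for the $\ell^1$-grid}\label{sec:main}

A {\em density} is a nonnegative function $F$ of mean 1, and $\Ent(F)=\E[F\ln F]$. If $X$ has density $F$, then $F_Z$ denotes its conditional density given $Z$, so that $\E\Ent(F_Z)=\Ent(F)+I(X;Z)$. We often use the fact that a random sign with mean $m$ has relative entropy at most $m^2$ with respect to a uniform sign.

\subsection{Three lemmas}

Let $\Lambda\ge\Lambda_0$, where $\Lambda_0$ is a large absolute constant, and put
$$r=2-\frac1{\ln\Lambda},\qquad u=\frac1\Lambda,\qquad\lambda=e^{-\Lambda},\qquad\theta=e^{-\Lambda/2}.$$
Then $3/2\le r<2$, $u^{r/2}=\sqrt e/\Lambda$ and $\lambda/\theta\le1/\Lambda$. For $a,b\ge0$ define
$$\psi(a,b)=(a+b)\Big|\frac{b-a}{a+b}\Big|^r,\qquad\omega(a,b)=(ab)^{r/2}(a+b)^{1-r},$$
both being 0 at the origin. Both functions are homogeneous of degree 1. The function $\omega$ is nondecreasing in each variable and at most $a+b$. The function $\psi$ is convex, hence subadditive, and its partial derivatives lie in $[1-2r,1]\subset[-3,1]$. It is also within constant factors of $|a^{1/r}-b^{1/r}|^r$. Consequently,
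\begin{gather}
(\sqrt a-\sqrt b)^2\le\psi(a,b)\le|a-b|,\qquad\psi(a,b)\ge b-3a,\label{eq:psi}\\
\psi(a,b)\le C\big(\psi(a,a')+\psi(a',b)\big).\label{eq:triangle}
\end{gather}

For $m\in[-1,1]^N$, let $P_m$ be the law of $N$ independent bits with means $um_1^2,\ldots,um_N^2$.

\begin{lemma}\label{lem:observe}
For $a,b\ge0$ and $m,m'\in[-1,1]^N$,
$$\sum_z\psi\big(aP_m(z),bP_{m'}(z)\big)\le\psi(a,b)+\frac C\Lambda\,\omega(a,b)\,\|m-m'\|_2^r.$$
\end{lemma}
\begin{proof}
We may assume that $a+b=1$ and $ab>0$. Write $P=P_m$ and $Q=P_{m'}$. Squared Hellinger distance is subadditive over products, and $y\mapsto\sqrt{1-uy^2}$ is $\sqrt u$-Lipschitz on $[-1,1]$. Hence
$$\sum_z\big(\sqrt{P(z)}-\sqrt{Q(z)}\big)^2\le2u\|m-m'\|_2^2.$$
Let $z$ have law $aP+bQ$, and put $\beta=b-a$ and $\beta'=(bQ-aP)/(aP+bQ)$. The sum in the lemma is $\E|\beta'|^r$. We have $\E\beta'=\beta$ and $\beta'-\beta=2ab(Q-P)/(aP+bQ)$. By Cauchy--Schwarz, $(\sqrt P+\sqrt Q)^2\le(aP+bQ)/(ab)$, so
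$$\E(\beta'-\beta)^2\le8abu\|m-m'\|_2^2.$$
Now use $|x+y|^r\le|x|^r+r|x|^{r-1}\mathrm{sgn}(x)y+C|y|^r$ and Jensen's inequality to get $\E|\beta'|^r\le|\beta|^r+C(abu)^{r/2}\|m-m'\|_2^r$.
\end{proof}

For $f:\{\pm1\}^N\to[0,\infty)$, let $m^f_i(y)$ be the conditional mean of $y_i$ given $y_{<i}$ under the probability measure proportional to $f$. We set it to 0 if the condition has zero mass. The next lemma shows that the whole vector $m^f$ is stable under a change of $f$.

\begin{lemma}\label{lem:stable}
For all $f,g:\{\pm1\}^N\to[0,\infty)$,
$$\sum_y\omega(f(y),g(y))\,\|m^f(y)-m^g(y)\|_2^r\le C\sum_y\psi(f(y),g(y)).$$
\end{lemma}
\begin{proof}
Normalise so that $\sum(f+g)=1$. Choose $(\xi,y)$ at random, giving $(-1,y)$ probability $f(y)$ and $(1,y)$ probability $g(y)$. Put
$$M_i=\E[\xi\mid y_{\le i}],\quad\beta=M_N,\quad\delta_i=m_i^g-m_i^f,\quad V=(1-\beta^2)\sum_i\delta_i^2.$$
We must show that $\E V^{r/2}\le C\E|\beta|^r$.

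With $\bar m_i=\E[y_i\mid y_{<i}]$, Bayes' formula gives
$$M_i-M_{i-1}=\frac{(1-M_{i-1}^2)\,\delta_i\,y_i}{2(1+\bar m_iy_i)}.$$
So on the event $E=\{\max_i|M_i|\le1/2\}$ we have $V\le C\sum_i(M_i-M_{i-1})^2$. Burkholder's inequality \cite{burkholder} bounds the $L^r$-norm of the square function of a martingale by $(r-1)^{-1}$ times the $L^r$-norm of its final value, for $1<r\le2$. Thus $\E[V^{r/2}1_E]\le C\E|\beta|^r$.

Next, Pinsker's inequality gives $I(\xi;y_i\mid y_{<i})\ge\frac18\E[(1-M_{i-1}^2)\delta_i^2]$. Since $\delta_i$ depends only on $y_{<i}$, it follows that
$$\E V\le\sum_i\E[(1-M_{i-1}^2)\delta_i^2]\le8I(\xi;y)\le8\E\beta^2.$$
Doob's inequality gives $\Pr(E^c)\le4\E\beta^2$. By H\"older's inequality, $\E[V^{r/2}1_{E^c}]\le8\E\beta^2\le8\E|\beta|^r$.
\end{proof}

Finally, let $\ell(a,q)=a\ln(a/q)-a+q$, which is nonnegative. The relative entropy between bits with means $a$ and $q$ is $\ell(a,q)+\ell(1-a,1-q)$.

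\begin{lemma}\label{lem:split}
For $m\in[-1,1]$ and $q\ge0$,
$$m^2\le m^21\{q\ge u\theta\}+|m|^r/\Lambda+8\ell(um^2,q).$$
\end{lemma}
\begin{proof}
If $|m|\le e^{-\Lambda/8}$, then $|m|^{2-r}\le e^{-\Lambda/(8\ln\Lambda)}\le1/\Lambda$. If $|m|>e^{-\Lambda/8}$ and $q<u\theta$, then $\ell(um^2,q)\ge um^2(\Lambda/4-1)\ge m^2/8$.
\end{proof}

\subsection{The discrete cube}

Give $\{\pm1\}^N$ the uniform measure. We write $x^i$ for $x$ with its $i$th sign changed, and $\E_J$ for conditional expectation given the coordinates in $J$.

\begin{proposition}\label{prop:cube}
Let $X$ have density $F$ on $\{\pm1\}^N$, with $\frac12\sum_i\E|F(x)-F(x^i)|\le s$. There are a finite-valued random variable $W$, jointly distributed with $X$, and a set $J=J(W)\subset[N]$ such that
$$I(X;W)\le4s,\qquad\E|J|\le4se^\Lambda,\qquad\E\big[\Ent(F_W)-\Ent(\E_JF_W)\big]\le Cs/\Lambda.$$
\end{proposition}

\begin{proof}
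For any density $F$, and $X$ with that density, define
$$\Phi_i(F)=\tfrac12\E\,\psi(F(x),F(x^i))=\E\big|\E[X_i\mid X_{-i}]\big|^r,\qquad\Phi=\sum_i\Phi_i.$$
In any ordering of the coordinates, $m_i=\E[X_i\mid X_{<i}]$ satisfies $\E m_i^2\le\E|m_i|^r\le\Phi_i(F)$. The chain rule therefore gives $\Ent(F)\le\Phi(F)$. Put
$$\Psi(F)=\Phi(F)+\sum_i\min\{\Phi_i(F),\lambda\}-\tfrac12\Ent(F),$$
so that $\Phi/2\le\Psi\le2\Phi$.

Among all ways of writing the given density as a finite mixture $F=\E F_W$, choose one that minimises $\E\Psi(F_W)$. The minimum is attained because the convex hull of the graph of $\Psi$ is compact. By (\ref{eq:psi}), $\Phi(F)\le s$, so $\E\Phi(F_W)\le4s$. Let $J=\{i:\Phi_i(F_W)>\lambda\}$. The first two assertions are now immediate. By minimality, no component $F_w$ can be decomposed further so as to lower the mean of $\Psi$. Hence the third assertion follows from the next claim.

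\begin{claim}
Suppose that $\Psi(F)\le\E\Psi(F_Z)$ for every finite-valued $Z$, and let $J=\{i:\Phi_i(F)>\lambda\}$. Then $\Ent(F)-\Ent(\E_JF)\le C\Phi(F)/\Lambda$.
\end{claim}

To prove this, order the coordinates with $J$ first. By the chain rule it suffices to bound $\sum_{i\notin J}\E m_i^2$. Given $X$, let $Z=(Z_i)_{i\notin J}$ be independent bits with means $um_i^2$.

Fix $j$, and let $f,g$ be the restrictions of $F$ to $x_j=-1$ and $x_j=1$. Changing $x_j$ leaves $m_i$ unchanged for $i\le j$, and changes it from $m_i^f$ to $m_i^g$ for $i>j$. Lemmas \ref{lem:observe} and \ref{lem:stable} therefore give
\begin{equation}\label{eq:cost}
\E\Phi_j(F_Z)\le(1+C/\Lambda)\Phi_j(F).
\end{equation}

Put $q_i=\Pr(Z_i=1\mid Z_{<i})$ and $J'=\{i\notin J:q_i\ge u\theta\}$. Markov's inequality gives $\E|J'|\le\Phi(F)/\theta$. The bits $Z_{<i}$ depend on $X$ only through $X_{<i}$, so $\E[X_i\mid X_{<i},Z_{<i}]=m_i$. By Jensen's inequality,
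$$\E\big[1\{i\in J'\}\Phi_i(F_Z)\big]=\E\big[1\{i\in J'\}\,|\E[X_i\mid X_{-i},Z]|^r\big]\ge\E\big[1\{i\in J'\}m_i^2\big].$$
In the expression for $\Psi(F_Z)$, bound $\min\{\Phi_i,\lambda\}$ by $\lambda$ for $i\in J\cup J'$, and by $\Phi_i$ otherwise. With (\ref{eq:cost}), this gives
$$0\le\E\Psi(F_Z)-\Psi(F)\le\frac{C\Phi(F)}\Lambda+\lambda\E|J'|-\sum_{i\notin J}\E\big[m_i^21\{q_i\ge u\theta\}\big]-\tfrac12I(X;Z).$$
Here $\lambda\E|J'|\le\Phi(F)/\Lambda$, so the last sum and $I(X;Z)$ are both at most $C\Phi(F)/\Lambda$. Moreover,
$$I(X;Z)=\sum_{i\notin J}I(X;Z_i\mid Z_{<i})\ge\sum_{i\notin J}\E\,\ell(um_i^2,q_i).$$
Summing Lemma \ref{lem:split} over $i\notin J$ yields $\sum_{i\notin J}\E m_i^2\le C\Phi(F)/\Lambda$. This proves the claim and the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\Lambda=C's/t$ for a large absolute constant $C'$, and choose an integer $R$ with $\Lambda\le2^R<2\Lambda$. Identify $i\in[k]$ with $[(i-1)/k,i/k)$, so that $A$ becomes a subset $\hat A$ of $[0,1)^n$. Let $U$ be uniform on $\hat A$, and let $X$ be the grid cell containing $U$. Let $X'\in\{\pm1\}^{nR}$ record the first $R$ binary digits of each coordinate of $U$, and let $F$ be its density.

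Along a random line in direction $j$, the function $1_{\hat A}$ has on average $b_j$ jumps, where $\sum_jb_j=\alpha s$. Changing the $a$th digit preserves each dyadic interval of length $2^{1-a}$. It therefore alters $1_{\hat A}$ on a set of measure at most $2^{1-a}b_j$. Summing over $a$ and $j$, and averaging out the later digits, shows that $F$ satisfies the hypothesis of Proposition \ref{prop:cube}.

Let $\kappa$ be the expected relative entropy of $\Law(U\mid X')$ with respect to the uniform measure on the dyadic cube specified by $X'$. We tensorise entropy inside each dyadic cube. A segment of length $2^{-R}$ on which $\hat A$ has density $v$ contributes $\alpha^{-1}v\ln(1/v)\le\alpha^{-1}$. It contributes nothing unless it contains a jump, and in direction $j$ this happens with probability at most $2^{-R}b_j$. Hence $\kappa\le2^{-R}s\le s/\Lambda$.

Apply Proposition \ref{prop:cube} to $X'$, taking $W$ conditionally independent of $U$ given $X'$. We obtain a set of digits. Let $J\subset[n]$ be the set of coordinates to which they belong. Parts (i) and (ii) follow at once.

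Given $W$ and the values of the chosen digits, $U$ has expected relative entropy at most $Cs/\Lambda+\kappa\le t$ with respect to the uniform measure on the set of points with these values. By the chain rule, this remains true if we condition on a finer partition of $[0,1)^n$.

Define $\cP$ as follows. Each $i\in[k]$ whose interval contains one of the points $a2^{-R}$, with $0<a<2^R$, is a singleton. The maximal runs of remaining elements are the other members. Thus $|\cP|<2^{R+1}\le Cs/t$. Each member of the common refinement of $\cP$ and the dyadic partition is either a whole member of $\cP$ or part of a singleton.

Let $B'$ be the box obtained by specifying the member of this refinement containing $U_j$, for every $j\in J$. The cell containing a uniform point of $B'$ is uniform in $B=B_J(X)$. By data processing,
$$\E\KL\big(\Law(X\mid W,B')\,\|\,\Unif(B)\big)\le t.$$
As $(J,B)$ is a function of $(W,B')$, convexity of relative entropy gives (iii). \qed

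\medskip
The sharpness example is a version of the dual tribes construction, which is also the basis of the example in \cite{kl}.

\begin{example}\label{ex}
Let $k$ be even, let $t,w\in\mathbb N$, and put $m=2^{w+2}t$. Split $n=mw$ coordinates into $m$ blocks of size $w$. Let $A$ be the set of points with some coordinate greater than $k/2$ in every block. Then $\alpha=(1-2^{-w})^m\ge e^{-8t}$ and $s=2mw/(2^w-1)\le16wt$. Every block disjoint from $J$ contributes a factor $1-2^{-w}$ to the density of $A$ in $B_J(x)$. So (iii) forces
$$\E|J|\ge m-2^wt\ge t\,2^{s/(16t)}.$$
With $k=2$, the same argument shows that Theorem \ref{thm:biased} is sharp at $p=1/2$.

Now let $\prod_jS_j$ be any product set in which $A$ has density at least $e^{-t}$. Let $\beta_j$ be the proportion of $S_j$ lying in $[k/2]$. A block contributes the factor $1-\prod\beta_j$, so at least $m/2$ blocks have $\prod2\beta_j\le1/2$. In such a block the numbers $\epsilon_j=(1-2\beta_j)_+$ sum to at least $1/2$, and $|S_j|/k\le1/(1+\epsilon_j)$. Hence the product set has measure at most $(2/3)^{m/2}$.

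Finally, let $\delta\le1/16$ and $w\ge1/\delta$. Add $\lfloor t/(2\delta)\rfloor$ new coordinates, each required to exceed $k/2$. Now $ct/\delta\le\ln(1/\alpha)\le t/\delta$, and the hypothesis of Corollary \ref{cor:small} holds with $L=C\delta w$. Every product set with density at least $\alpha^\delta$ has measure at most $\alpha^{c\delta2^w}$, and $\delta2^w\ge c\,e^{cL/\delta}$.
\end{example}

\section{Juntas and small sets}\label{sec:cor}

We first check that Theorem \ref{thm:main} contains the junta theorem, by a standard random covering argument.

\begin{proof}[Proof of Theorem \ref{thm:befks}]
By taking complements and discarding trivial cases, we may assume that $\epsilon<\alpha\le1/2$. Then $s\ge1$. Apply Theorem \ref{thm:main} with $t=\epsilon/(18\alpha)$, and put $\rho_J(x)=\Pr(X=x\mid J)/\Pr(X=x)$. We have $\E(\ln\rho_J(X))_+\le I(X;J)+1\le5s$. So $\Pr(\rho_J(X)>\Gamma)\le t$ for $\Gamma=e^{5s/t}$.

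Take $M=\lceil\Gamma/t^2\rceil$ independent copies $J_1,\ldots,J_M$ of $J$, independent of $X$, and let
$$J^*=\bigcup_iJ_i,\qquad\bar\rho=\frac1M\sum_i\rho_{J_i}1\{\rho_{J_i}\le\Gamma\}.$$
For fixed $x$, the mean of $\bar\rho(x)$ is $\Pr(\rho_J(x)\le\Gamma\mid X=x)$, and its variance is at most $\Gamma/M\le t^2$. Hence $\E(1-\bar\rho(X))_+\le2t$.

Let $d(x)$ be the density of $A$ in $B_{J^*}(x)$. Since $J^*\supset J_i$, part (iii) and the chain rule give $\E[\rho_{J_i}(X)\ln(1/d(X))]\le t$. Therefore $\E[1-d(X)]\le3t$. Also $\E|J^*|\le\exp(Cs/t)$. By Markov's inequality we can fix $J^*$ with $\E[1-d(X)]\le9t$ and $|J^*|\le\exp(Cs/t)$. The junta $1\{d\ge1/2\}$ then differs from $1_A$ on a set of measure at most $2\alpha\E[1-d(X)]\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:small}]
Put $D=\ln(1/\alpha)$ and $K=L/(\delta\epsilon)$. Apply Theorem \ref{thm:main} with $t=\delta\epsilon D/2$, which is at most $s$ by Theorem \ref{thm:bl}. By Markov's inequality, $|A\cap B|/|B|\ge\alpha^\delta$ with probability at least $1-\epsilon/2$. Further,
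$$\E\ln|B|\ge H(X\mid J,B)\ge\ln|A|-I(X;J)-H(B\mid J),$$
so that
\begin{equation}\label{eq:volume}
\E\ln(k^n/|B|)\le D+I(X;J)+\E|J|\ln|\cP|.
\end{equation}

If $D\le n$, then the choice $d=\lceil D\rceil$ shows that $s\le2eLD$. Thus $s/t\le CK$, and (\ref{eq:volume}) is at most $e^{CK}D$. If $D>n$, then the choice $d=n$ shows that $|\cP|\le CKe^{D/n}$. Using $|J|\le n$ and $I(X;J)\le n\ln2$, we again find that (\ref{eq:volume}) is at most $e^{CK}D$.

By Markov's inequality, $\ln(k^n/|B|)\le(2/\epsilon)e^{CK}D$ with probability at least $1-\epsilon/2$. Since $X\in B$, the corollary follows.
\end{proof}

\section{The biased theorem}\label{sec:biased}

For small $p$, the entropy of a density is no longer bounded in terms of its influences. We will restore such a bound by repeatedly moving elements into the set $S$.

\subsection{Previous results and set-up}

Let $\mathrm N_\rho$ be the noise operator, which keeps each coordinate with probability $\rho$ and otherwise resamples it. We use the following form of global hypercontractivity. It is the case $q=4$ of the main theorem of \cite{klm}, which sharpens an inequality of \cite{kllm}.

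\begin{theorem}[Keller, Lifshitz, Marcus]\label{thm:klm}
Let $(\Omega,\mu)$ be a finite probability space, let $f:\Omega^n\to\mathbb R$, and let $K\ge1$. Suppose that $\|f_{T\to y}\|_2\le K^{|T|}\|f\|_2$ for all $T\subset[n]$ and $y\in\Omega^T$, where $f_{T\to y}$ is the restriction of $f$. Then $\|\mathrm N_\rho f\|_4\le\|f\|_2$ for $\rho\le(\ln4)/(128K)$.
\end{theorem}

To prove Theorem \ref{thm:biased}, it suffices to find, for each $\Lambda\ge\Lambda_0$, a set $S$ with
\begin{equation}\label{eq:goal}
|S|\le2se^\Lambda,\qquad\mu_p(A\mid x\supset S)\ge e^{-Cs/\Lambda}.
\end{equation}
Replace each coordinate by the OR of $N$ new bits of bias $p'$, where $1-(1-p')^N=p$. Since $Np'(1-p')^{N-1}\le p$, this does not increase $s$. Fixing new bits to 1 amounts to fixing at most as many old ones. As $N\to\infty$, both $p'$ and $Np'^2$ tend to 0. So we may assume that
$$p\le1/4,\qquad np^2\le s/\Lambda,\qquad p\Inf_p(A)\le s\mu_p(A).$$

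Let $\Omega=\{0,+1,-1\}$, with $\mu(\pm1)=p$. For a vector $x$ over $\Omega$, let $Y=\{j:x_j\ne0\}$ and $x^+=\{j:x_j=1\}$. Then $x^+$ has law $\mu_p$, and given $Y$ the signs are uniform.

A {\em state} is a pair $(S,F)$, where $S\subset[n]$ and $F$ is a density on $\Omega^{[n]\setminus S}$ supported on $\{x:S\cup x^+\in A\}$. Every state satisfies
$$\mu_p(A\mid x\supset S)\ge e^{-\Ent(F)}.$$
Let $X$ have density $F$. We call the state {\em global} if $\Pr(T\subset Y)\le(32p)^{|T|}$ for all $T\subset[n]\setminus S$.

When a coordinate $j$ is understood, $f_0,f_+,f_-$ denote the restrictions of $F$ to the three values of $x_j$. Let $\psi^+(a,b)=\psi(a,b)1\{b>a\}$, and define
$$\Phi^\pm(F)=\sum_jp\,\E\psi(f_0,f_\pm),\qquad\Phi=\Phi^++\Phi^-,\qquad\Phi^\uparrow(F)=\sum_jp\,\E\psi^+(f_0,f_+).$$
Put $V(S,F)=\Phi(F)+\lambda|S|$, and let $V^*$ be the minimum of $V$ over all states. The state with $S=\emptyset$ and $F=1_A(x^+)/\mu_p(A)$ shows that $V^*\le s$.

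Finally, let $m_i=\E[X_i\mid Y,X_{<i}]$ and $\tau(F)=\sum_i\E m_i^2$. By Jensen's inequality and (\ref{eq:triangle}),
\begin{equation}\label{eq:tau}
\tau(F)\le\sum_i\E|m_i|^r\le\sum_jp\,\E\psi(f_-,f_+)\le C\Phi(F).
\end{equation}

\subsection{Four lemmas on states}

\begin{lemma}\label{lem:entropy}
Every global state satisfies $\Ent(F)\le C(\tau(F)+\Phi^-(F))\le C\Phi(F)$.
\end{lemma}
\begin{proof}
Let $P$ be conditional expectation given $Y$. For positive $v$, the Gibbs variational principle and the chain rule give
$$\E\ln\frac{v(X)}{Pv(X)}\le\E\KL\big(\Law(X\mid Y)\,\|\,\mu(\cdot\mid Y)\big)\le\tau(F).$$

Let $E_j$ resample $x_j$ within $\{0,-1\}$ and leave the value $+1$ alone. Put $\mathcal L=\sum_j(E_j-\mathrm{Id})$ and $Q=e^{(\ln2)\mathcal L}=\prod_j\frac12(\mathrm{Id}+E_j)$. As in \cite{dv}, we use the inequality $(a/x-b/y)(x-y)\le(\sqrt a-\sqrt b)^2$. With (\ref{eq:psi}) it gives, for every positive $v$,
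$$-\E_\mu\Big[F\,\frac{\mathcal Lv}v\Big]=\sum_j\frac{p(1-2p)}{1-p}\,\E\Big[\Big(\frac{f_0}{v_0}-\frac{f_-}{v_-}\Big)(v_0-v_-)\Big]\le\Phi^-(F).$$
Integrating along the semigroup, we obtain $\E\ln(v(X)/Qv(X))\le\Phi^-(F)$.

The operator $R=QPQ$ acts independently on the coordinates and preserves $\mu$. On one coordinate it moves any $a$ to any $b$ with probability at least $\mu(b)/12$. (To pass between $0$ and $\pm1$, go through $-1$.) Hence $R=R'\mathrm N_{11/12}$, where $R'$ is a $\mu$-preserving product Markov operator, which commutes with $\mathrm N_{11/12}$.

Globalness gives $\E[F\mid x_T=y]\le32^{|T|}$ for all $T$ and $y$. So Theorem \ref{thm:klm} applies to $f=\sqrt F$ with $K=6$, and $\|R^lf\|_4\le1$ for some absolute constant $l$. By the Gibbs principle, $4\E\ln R^lf(X)\le\Ent(F)$. On the other hand, $\E\ln f(X)=\frac12\Ent(F)$. Telescoping the bounds for $P$ and $Q$, starting from $v=f+\epsilon$ and letting $\epsilon\to0$, we get
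$$\tfrac14\Ent(F)\le\E\ln\frac{f(X)}{R^lf(X)}\le l\big(\tau(F)+2\Phi^-(F)\big).$$
The second inequality of the lemma follows from (\ref{eq:tau}).
\end{proof}

The function $\psi^+$ is convex and homogeneous, and vanishes for $b\le a$. Hence
\begin{equation}\label{eq:rep}
\psi^+(a,b)=\int_1^\infty(b-\kappa a)_+\,d\nu(\kappa)
\end{equation}
for some positive measure $\nu$. In particular, it is nonincreasing in $a$.

\begin{lemma}\label{lem:monotone}
Every state satisfies $V^*\le\Phi^\uparrow(F)+\lambda|S|+8np^2$.
\end{lemma}
\begin{proof}
Let $\bar F=\E_\mu[F\mid x^+]$. Averaging at coordinate $j$ replaces $f_0$ by a function that is at least $f_0-\frac p{1-p}f_0$. We have $\E f_0\le2$, and $\psi^+$ is convex and 3-Lipschitz in its first variable. Therefore $\Phi^\uparrow(\bar F)\le\Phi^\uparrow(F)+8np^2$.

Consider the states $(S,G)$ for which $G$ depends only on $x^+$ and $\Phi^\uparrow(G)\le\Phi^\uparrow(\bar F)$. Choose one maximising $\E_\mu[G\,|x^+|]$. It suffices to show that $G$ is increasing in $x^+$, for then $\Phi(G)=\Phi^\uparrow(G)$.

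Fix $i$. On each edge of the $p$-biased cube in direction $i$, apply the map
$$U(a_0,a_1)=(\min\{a_0,\bar a\},\max\{a_1,\bar a\}),\qquad\bar a=(1-p)a_0+pa_1.$$
Since $A$ is increasing, we obtain a state. The $i$th term of $\Phi^\uparrow$ is unchanged. The map $U$ is homogeneous and preserves order and means, so, as in \cite{ct},
$$\E(Ub-\kappa Ua)_+\le\E\big[U\max\{b,\kappa a\}-U(\kappa a)\big]=\E(b-\kappa a)_+.$$
By (\ref{eq:rep}), no other term of $\Phi^\uparrow$ increases. Unless $G$ was already increasing in direction $i$, the quantity $\E_\mu[G\,|x^+|]$ has strictly increased, a contradiction.
\end{proof}

A {\em rule} produces a random outcome $o$, which specifies a set $T=T(o)$ of {\em selected} coordinates. Its law $K(o\mid Y)$ given $X$ depends only on $Y$. We require that $K(o\mid Y)=0$ unless $T(o)\subset Y$, and that $K(o\mid\cdot)$ is nonincreasing on $\{Y:Y\supset T(o)\}$. A rule followed by another rule, which may depend on the first outcome, is again a rule.

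Let $F^o$ be the conditional density, given $o$, of the unselected coordinates. Then $(S\cup T,F^o)$ is a state, because $A$ is increasing. Let $\pi_j$ be the probability that $j$ is selected when the rule is run on $Y\cup\{j\}$, and put
$$\err=\sum_j2p\,\E[\pi_jf_0]=\frac{2p}{1-2p}\sum_j\E\big[1\{j\notin Y\}\pi_j\big].$$
Here the first expectation is with respect to $\mu$ and the second with respect to the law of $X$.

\begin{lemma}\label{lem:rule}
For every state and every rule,
\begin{align*}
\E\Phi(F^o)&\le\Phi(F)-\E|T|+4\err,\\
\E\Phi^\uparrow(F^o)&\le\Phi^\uparrow(F)-\sum_jp\,\E[\pi_j\psi^+(f_0,f_+)].
\end{align*}
\end{lemma}
\begin{proof}
Fix $j$. For an outcome $o$ with $j\notin T(o)$, let $K_0=K(o\mid Y\setminus\{j\})$ and $K_1=K(o\mid Y\cup\{j\})$. Then $K_0\ge K_1$, and these quantities sum over such outcomes to $1$ and $1-\pi_j$ respectively. By convexity, averaging out the selected coordinates can only decrease the $j$th terms of $\Phi$ and $\Phi^\uparrow$.

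By subadditivity, $\psi(K_0f_0,K_1f_\pm)\le K_1\psi(f_0,f_\pm)+(K_0-K_1)f_0$. Summing over $o$ and using (\ref{eq:psi}), we get at most $\psi(f_0,f_\pm)-\pi_j(f_\pm-4f_0)$. Since $p\,\E[\pi_j(f_++f_-)]=\Pr(j\in T)$, the first inequality follows. The second follows in the same way from $\psi^+(K_0f_0,K_1f_+)\le K_1\psi^+(f_0,f_+)$.
\end{proof}

The next lemma is a randomised form of the usual passage to a restriction of maximal density. Its proof uses the optimality condition for a log-optimal portfolio \cite{cover}.

\begin{lemma}\label{lem:global}
For every state there is a probability vector $(w_T)_{T\subset[n]\setminus S}$ such that
$$K(T\mid Y)=\frac{w_T(32p)^{-|T|}1\{T\subset Y\}}{\sigma(Y)},\qquad\sigma(Y)=\sum_{T\subset Y}w_T(32p)^{-|T|},$$
defines a rule with the following properties. It selects $T$ with probability $w_T$, every resulting state is global, and $\err\le\E|T|/8$. (If $\sigma(Y)=0$, the rule selects $\emptyset$. This has probability zero.)
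\end{lemma}
\begin{proof}
The function $\sigma$ is nondecreasing, so $K$ is a rule. Choose $w$ to maximise $\E\ln\sigma(Y)$. Then $\sigma(Y)>0$ almost surely, and differentiation gives
\begin{equation}\label{eq:kkt}
\E\big[1\{T\subset Y\}/\sigma(Y)\big]\le(32p)^{|T|}\quad\text{for all }T,
\end{equation}
with equality when $w_T>0$. So $T$ is selected with probability $w_T$.

Applying (\ref{eq:kkt}) to $T\cup T'$, for $T'$ disjoint from $T$, gives $\Pr(T'\subset Y\mid T)\le(32p)^{|T'|}$. Applying it to $T\setminus\{j\}$, for $j\in T$, gives
$$\E\big[1\{j\notin Y\}K(T\mid Y\cup\{j\})\big]\le\frac{w_T}{32p}.$$
Multiplying by $2p/(1-2p)\le4p$ and summing over $T$ and $j\in T$ bounds $\err$.
\end{proof}

\subsection{Proof of the biased theorem (Theorem \ref{thm:biased})}

By Lemmas \ref{lem:rule} and \ref{lem:global}, the minimum $V^*$ is attained at a global state. Let $\gamma>0$ be a small absolute constant, to be fixed at the end; the constants $C$ and $c$ do not depend on it. Choose a global state $(S,F)$ minimising $V(S,F)-\gamma\Ent(F)$. Then
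\begin{equation}\label{eq:near}
V(S,F)\le V^*+\gamma\Ent(F).
\end{equation}
Lemma \ref{lem:entropy} gives $V(S,F)\le2s$ if $\gamma$ is small, so $|S|\le2se^\Lambda$. To prove (\ref{eq:goal}), it remains to show that $\Ent(F)\le Cs/\Lambda$.

Relabel the coordinates outside $S$ as $1,\ldots,N$. From now on $X$ and $m_i$ refer to this state. Given $X$, let $Z_1,\ldots,Z_N$ be independent bits with means $um_i^2$.

\begin{claim}\label{claim:cost}
$\E\Phi(F_Z)\le\Phi(F)+Cs/\Lambda$.
\end{claim}
\begin{proof}
Fix $j$ and a sign $a$. Also fix $Y\setminus\{j\}$, and regard $f_0$, $f_\pm$ and $g=(f_++f_-)/2$ as functions of the signs on this set. Changing $x_j$ from $0$ to $a$ changes $m_i$ from $m_i^{f_0}$ to $m_i^g$ for $i<j$, and from $m_i^{f_0}$ to $m_i^{f_a}$ for $i>j$. It changes the $j$th entry from 0 to $m_j$. By Lemma \ref{lem:observe}, the corresponding term of $\Phi$ increases by at most
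$$\frac C\Lambda\,p\,\E\Big[\omega(f_0,f_a)\big(\|m^{f_0}-m^g\|_2^r+\|m^{f_0}-m^{f_a}\|_2^r+|m_j|^r\big)\Big].$$
We have $\omega(f_0,f_a)\le2\omega(f_0,g)$ and $2\psi(f_0,g)\le\psi(f_0,f_+)+\psi(f_0,f_-)$. So by Lemma \ref{lem:stable}, the first two terms contribute at most $C\Phi(F)/\Lambda$ when summed over $j$ and $a$. For the third, (\ref{eq:psi}) gives
$$\omega(f_0,f_a)|m_j|^r\le(f_0+f_a)|m_j|^r\le\psi(f_0,f_a)+4f_a|m_j|^r,$$
and we apply (\ref{eq:tau}).
\end{proof}

We now reveal the bits one at a time, restoring globalness after each. At step $i$, first reveal $Z_i$. Then apply the rule of Lemma \ref{lem:global} to the current conditional law of the coordinates not yet selected, and reveal the set $T_i$ that it selects. (After a history of probability zero, select nothing.)

Let $h_i$ be the history up to the end of step $i$. Put $h=h_N$ and $T=\bigcup_iT_i$, and let $(S\cup T,F^h)$ be the final state, which is global. Write $w^{i,z}$ and $\sigma_{i,z}$ for the data of the rule used when $Z_i=z$. These are determined by $h_{i-1}$. Define
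$$q_{i,z}=\Pr(Z_i=z\mid h_{i-1})\,\sigma_{i,z}(Y),\qquad q_i=q_{i,1},\qquad\cI=\sum_i\E\,\ell(um_i^2,q_i).$$

\begin{claim}\label{claim:info}
$\E|T|\le Cs/\Lambda$ and $\cI\le Cs/(\gamma\Lambda)$.
\end{claim}
\begin{proof}
For a fixed value $z$ of $Z$, the $N$ selections form a single rule, applied to $F_z$. Split its quantity $\err$ according to the step $i$ at which $j$ is selected. The earlier outcomes do not contain $j$, so they become no less likely if the first $i-1$ rules are run on $Y$ instead of $Y\cup\{j\}$. After averaging over $z$, the contribution of step $i$ is therefore at most the expected value of $\err$ for the $i$th rule alone. This is at most $\E|T_i|/8$. Lemma \ref{lem:rule} and Claim \ref{claim:cost} now give
\begin{equation}\label{eq:phi}
\E\Phi(F^h)\le\Phi(F)+Cs/\Lambda-\tfrac12\E|T|.
\end{equation}

Let $G_i$ be the density of $X$ on $\Omega^N$ given $h_i$, and let $P_i(z)=\Pr(Z_i=z\mid X)$. By Bayes' formula,
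$$\frac{G_i(X)}{G_{i-1}(X)}=\frac{P_i(Z_i)}{q_{i,Z_i}}\,(32p)^{-|T_i|}.$$
The state before step $i$ is global, so $\E[\sigma_{i,z}(Y)\mid h_{i-1}]\le1$. Thus $\E(q_{i,0}+q_{i,1})\le1$, and
$$\E\ln\frac{P_i(Z_i)}{q_{i,Z_i}}=\E\sum_z\ell(P_i(z),q_{i,z})+1-\E\sum_zq_{i,z}\ge\E\,\ell(um_i^2,q_i).$$
Also $G_N\le p^{-|T|}F^h$ pointwise. Taking logarithms and telescoping, we obtain
\begin{equation}\label{eq:ent}
\E\Ent(F^h)\ge\Ent(F)+\cI-\E|T|\ln32.
\end{equation}

The final states are global. So the choice of $(S,F)$, together with (\ref{eq:phi}) and (\ref{eq:ent}), gives
$$0\le Cs/\Lambda-\big(\tfrac12-\lambda-\gamma\ln32\big)\E|T|-\gamma\cI.$$
This proves the claim.
\end{proof}

\begin{claim}\label{claim:gain}
Let $\tau_1=\sum_i\E[m_i^21\{q_i\ge u\theta\}]$. Then $\tau_1\le C\gamma\Ent(F)+Cs/\Lambda$.
\end{claim}
\begin{proof}
We apply one more rule. Given $h$, consider the pairs $(i,U)$ with $w^{i,1}_U>0$ and $U\cup\{i\}\subset Y$. Mark each independently with probability $1-e^{-c_{i,U}}$, where
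$$c_{i,U}=\frac{\Pr(Z_i=1\mid h_{i-1})\,w^{i,1}_U\,(32p)^{-|U|}}{u\theta}.$$
The outcome is the set of marked pairs, and it selects the union $T'$ of the sets $U\cup\{i\}$. This is a rule, since enlarging $Y$ only adds pairs that must remain unmarked.

We have $\sum_{U\subset Y}c_{i,U}=q_i/(u\theta)$. So if $i\in Y$ and $q_i\ge u\theta$, then $i\in T'$ with conditional probability at least $1/2$. By globalness of the state before step $i$, and by Claim \ref{claim:info},
$$\E|T'|\le\frac1{u\theta}\sum_i\E\Big[\Pr(Z_i=1\mid h_{i-1})\sum_Uw^{i,1}_U(|U|+1)\Big]\le\frac{\E|T|+u\tau(F)}{u\theta}\le\frac{Cs}\theta.$$
Hence $\lambda\E|T\cup T'|\le Cs/\Lambda$.

For fixed $Z$, all the selections together form one rule, applied to $F_Z$. Let $F'$ be the resulting density, and let $f_0,f_\pm$ now denote the restrictions of $F_Z$. Since $0\le\pi_j\le1$, Lemma \ref{lem:rule} and (\ref{eq:triangle}) give
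\begin{align*}
\E\Phi^\uparrow(F')&\le\E\Phi(F_Z)-\sum_jp\,\E\big[\pi_j\big(\psi(f_0,f_+)+\psi(f_0,f_-)\big)\big]\\
&\le\E\Phi(F_Z)-c\sum_jp\,\E[\pi_j\psi(f_-,f_+)].
\end{align*}
The $j$th term of the last sum equals $\E[1\{j\in T\cup T'\}|\beta_j|^r]$, where $\beta_j=\E[X_j\mid Y,X_{-j},Z]$. It is therefore at least $\frac12\E[1\{q_j\ge u\theta\}|\beta_j|^r]$.

The selections depend on $X$ only through $(Y,Z)$, so $\beta_j=\E[X_j\mid Y,X_{-j},h]$. The history $h_{j-1}$ depends on $X$ only through $(Y,X_{<j})$, so $\E[\beta_j\mid Y,X_{<j},h_{j-1}]=m_j$. As $q_j$ is a function of $(Y,h_{j-1})$, Jensen's inequality shows that the last sum is at least $\tau_1/2$.

Apply Lemma \ref{lem:monotone} to the states $(S\cup T\cup T',F')$ and average. With Claim \ref{claim:cost} and $np^2\le s/\Lambda$, we obtain
$$V^*\le V(S,F)+Cs/\Lambda-c\tau_1.$$
The claim now follows from (\ref{eq:near}).
\end{proof}

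By Lemma \ref{lem:split}, (\ref{eq:tau}), and Claims \ref{claim:info} and \ref{claim:gain},
$$\tau(F)\le\tau_1+Cs/\Lambda+8\cI\le C\gamma\Ent(F)+Cs/(\gamma\Lambda).$$
By Lemma \ref{lem:monotone} and (\ref{eq:near}),
$$\Phi^-(F)\le\Phi(F)-\Phi^\uparrow(F)\le\gamma\Ent(F)+8s/\Lambda.$$
Lemma \ref{lem:entropy} therefore gives $\Ent(F)\le C\gamma\Ent(F)+Cs/(\gamma\Lambda)$. Fixing $\gamma$ so that $C\gamma\le1/2$ proves (\ref{eq:goal}). Taking $\Lambda$ to be a large constant multiple of $s/t$ completes the proof. \qed

\section{Conclusions and Open Problems}\label{sec:open}

Theorem \ref{thm:main} determines, up to the constant in the exponent, how many coordinates are needed to bring a subset of the grid to density $e^{-t}$ around a typical point. Theorem \ref{thm:biased} is weaker in one respect: it finds a single set $S$, and we have not shown that such sets cover most of $A$.

\begin{question}
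In the setting of Theorem \ref{thm:biased}, can one choose $S(x)\subset x$ so that, for $X$ with law $\mu_p(\cdot\mid A)$,
$$\E|S(X)|\le t\exp(Cs/t)\qquad\text{and}\qquad\E\ln\frac1{\mu_p(A\mid y\supset S(X))}\le t\,?$$
\end{question}

We also do not know whether the dependence on $\epsilon$ in Corollary \ref{cor:small} is optimal. Finally, the two conjectures of \cite{befks} on maps between discrete tori are not addressed here.

\end{document}
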